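\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbP}{\mathbb P}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbH}{\mathbb H}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcI}{\mathcal I}
\newcommand{\mcJ}{\mathcal J}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcX}{\mathcal X}
\newcommand{\Hinv}{H^{\mathrm{inv}}}
\newcommand{\Coef}{\mathrm{Coef}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\onu}{\overline{\nu}}
\newcommand{\cor}[1]{\left\langle #1\right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
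\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Mirror symmetry for an arbitrary quasihomogeneous singularity]{Extended FJRW theory and the mirror symmetry for an arbitrary quasihomogeneous singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{FJRW theory, Frobenius manifold, primitive form, non-invertible polynomial, mirror symmetry}
\subjclass[2020]{14N35, 14J33, 53D45}

\begin{abstract}
The Landau--Ginzburg mirror symmetry identifies the FJRW theory of an invertible polynomial with the Saito theory of its transpose. We prove a genus~$0$ mirror theorem for every nondegenerate quasihomogeneous polynomial, invertible or not, and every admissible group of diagonal symmetries. The mirror is a function on a Gorenstein affine toric variety, whose coordinate ring is spanned by the twists of an extended FJRW theory. We construct a primitive form for this function and show that the resulting Frobenius manifold is the FJRW Frobenius manifold on the monodromy invariant part of the state space, which contains all the narrow sectors. The flat coordinates and the primitive form are expressed through extended intersection numbers, which answers a question of A.~Buryak in this generality.
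\end{abstract}

\maketitle

\section{Introduction}

Let $W(x_1,\ldots,x_N)$ be a quasihomogeneous polynomial with an isolated critical point, and let $G$ be an admissible group of its diagonal symmetries. The A-model of the pair $(W,G)$ is the Fan--Jarvis--Ruan--Witten (FJRW) theory~\cite{FJR13}, an intersection theory on the moduli spaces of curves with roots of the canonical bundle. In genus~$0$ it defines a Frobenius manifold. The B-model is the Frobenius manifold which K.~Saito attached to a function equipped with a primitive form~\cite{Sai83}. The Landau--Ginzburg mirror symmetry is the expectation that the first structure is an instance of the second.

\bigskip

This expectation has been made precise, and proved, for \emph{invertible} polynomials, that is, for polynomials with exactly $N$ monomials. The mirror function $W^T$ is then obtained by transposing the square matrix of exponents~\cite{BH93,Kra09}. For the maximal group the mirror theorem holds in all genera~\cite{HLSW22,HPSV}. Explicit genus~$0$ formulas are known for Fermat polynomials~\cite{CIR14,RR17} and for chain polynomials~\cite{Gue16}, and the polynomial $x^p+y^q$ with an arbitrary group was recently treated in~\cite{HL26}.

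\bigskip

Invertible polynomials are very special: they are sums of polynomials of three explicit types~\cite{KS92}. For example, no invertible polynomial has the same weights as
\begin{gather}\label{eq:example}
x_1^{16}+x_1x_2^5+x_1x_3^3+x_2^2x_3^2.
\end{gather}
Outside the invertible case the mirror need not be an isolated hypersurface singularity (see~\cite{Cor15} and Section~\ref{subsection:example}). Toric candidates for it were proposed by P.~Clarke~\cite{Cla08} and L.~Borisov~\cite{Bor13}. For arbitrary $W$, M.~Shoemaker~\cite{Sho21} found a hypergeometric generating series for a quasimap variant of the FJRW invariants (see also~\cite{AL23}), and Y.~Shen and M.~Zhang~\cite{SZ23} conjectured a mirror formula for polynomials of general type. We do not know of a mirror theorem for the FJRW theory of a general $W$. One difficulty is that, even in genus~$0$, the virtual class is not the Euler class of a vector bundle. Another is that the toric candidate is singular, so Saito's theory does not apply to it as it stands.

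\bigskip

There is also a second problem. The transposition is a combinatorial rule, and one would like to see the mirror inside the A-model. A.~Buryak~\cite{Bur20} asked for an A-model description of the primitive form and of the relation between the deformation parameters and the flat coordinates. He gave one for the singularities $A_{r-1}$ and $D_4$, using the extended $r$-spin theory of~\cite{JKV01,BCT19}. For $x^r+y^s$ a description by open invariants was given in~\cite{GKT22}. We put the two problems together.

\begin{question}\label{question}
What is the mirror of an arbitrary pair $(W,G)$, and how can one obtain it, together with its flat coordinates and its primitive form, from the A-model?
\end{question}

In this paper we answer this question in genus~$0$. We allow the spin bundles to be twisted at a marked point by any vector for which the superpotential $W$ remains a holomorphic differential. Some coordinates of this vector may be negative. When marked points collide, their twists add up, so the twists form a semigroup~$P$. The mirror space is $Y=\operatorname{Spec}\mbC[P]$, and the mirror function $W^\vee$ has one monomial for each of the $N$ spin bundles. This is the toric candidate mentioned above. For invertible $W$ and the maximal group it is the pair $(\mbC^N,-W^T)$.

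\bigskip

We prove that $W^\vee$ has compact critical locus on a crepant orbifold resolution of~$Y$. This gives a higher residue pairing and a Brieskorn lattice. Our main result, Theorem~\ref{theorem:main}, says that there is a primitive form whose Frobenius manifold is the FJRW Frobenius manifold on the subspace $\Hinv$ of the state space which is fixed by the monodromy of the coefficients of $W$. Theorem~\ref{theorem:I-function} gives a hypergeometric formula for all genus~$0$ correlators of $\Hinv$, and Theorem~\ref{theorem:answer} expresses the flat coordinates and the primitive form by extended intersection numbers. No classification of polynomials is used.

\bigskip

Let us state the scope of these results. The space $\Hinv$ contains all the narrow sectors. It is the whole state space for invertible $W$ with the maximal group, and the whole even part for the polynomial~\eqref{eq:example}. We do not treat higher genus, and the broad classes outside $\Hinv$ are treated only for homogeneous polynomials (Corollary~\ref{corollary:homogeneous}). For broad sectors we use the construction of the FJRW theory by Y.-H.~Kiem and J.~Li~\cite{KL20}. On narrow sectors it agrees with the analytic and the matrix factorization constructions~\cite{CLL15}, so the formulas for narrow correlators hold in all three.

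\begin{remark}
Colliding markings were used in the FJRW theory of Fermat polynomials by D.~Ross and Y.~Ruan~\cite{RR17} and by Y.~Zhou~\cite{Zho20}. Our wall-crossing argument follows the idea of Zhou's master space, and the shape of the resulting formula goes back to~\cite{AG08}. The construction of the higher residue pairing by compactly supported forms is taken from~\cite{LLS13}.
\end{remark}

\subsection*{Plan of the paper}

In Section~\ref{section:statement} we describe the two models and formulate the main result. In Section~\ref{section:extended} we introduce the extended FJRW theory and compute the A-model. In Section~\ref{section:pairing} we compute the higher residue pairing. In Section~\ref{section:proof} we deduce the mirror theorem and answer Question~\ref{question}. Section~\ref{section:examples} contains examples.


\section{Landau--Ginzburg mirror symmetry for an arbitrary singularity}\label{section:statement}

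Let $W=\sum_{m\in A}c_mx^m$, where $A\subset\mbZ_{\ge0}^N$ and $c_m\ne0$. We assume that $m\cdot q=1$ for all $m\in A$ and some $q\in\mbQ_{>0}^N$. We also make the usual nondegeneracy assumption of the FJRW theory: the origin is an isolated critical point of $W$, and $W$ has no monomials $x_ix_j$ with $i\ne j$. Then $q_j\le\frac12$, and the group $G_W$ of diagonal symmetries of $W$ is finite. Fix a subgroup $G\subset G_W$ containing~$e^{2\pi iq}$.

We will often use the following consequence of nondegeneracy.
\begin{itemize}
\item[$(*)$] If $W$ vanishes on the coordinate subspace $\mbC^I$, then for at least $|I|$ indices $j\notin I$ it contains a monomial of the form $x_j\prod_{i\in I}x_i^{a_i}$.
\end{itemize}
Indeed, otherwise fewer than $|I|$ partial derivatives of $W$ are non-zero on $\mbC^I$, and they have a non-trivial common zero there.

Let $e_1,\ldots,e_N$ be the standard basis of $\mbZ^N$. We write $\rho:=\sum e_j$ and $|\nu|:=\sum\nu_j$. Define
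$$
\Lambda:=\{\nu\in\mbQ^N\mid e^{2\pi i\nu}\in G\},\qquad P:=\{\mu\in\Lambda\mid m\cdot\mu\ge0\text{ for all }m\in A\}.
$$
The dual lattice $\Lambda^\vee\supset A$ consists of the exponents of the $G$-invariant Laurent monomials. A \emph{twist} is an element of the set
$$
q+P=\{\nu\in\Lambda\mid m\cdot\nu>0\text{ for all }m\in A\}.
$$
A twist is \emph{reduced} if it lies in the cube $[0,1]^N$. For a twist $\nu$ let $\onu$ be the point of $(\nu+\mbZ^N)\cap[0,1]^N$ nearest to $\nu$. It is again a twist, because $\nu_j>0$ implies $\onu_j>0$.

If $\nu$ is reduced, then $W$ vanishes on the coordinate subspace $V_\nu:=\mbC^{\{j\mid\nu_j=0\}}$. Every index $j$ provided by $(*)$ for this subspace has $\nu_j=1$. So $\nu$ has at least as many coordinates equal to $1$ as coordinates equal to~$0$. We call $\nu$ \emph{balanced} if these two numbers are equal, and \emph{excessive} otherwise.

\subsection{A-model}\label{subsection:A-model}

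For $\gamma\in G$ let $V^\gamma\subset\mbC^N$ be the fixed subspace, $N_\gamma$ its dimension, and $Z_\gamma:=V^\gamma\cap W^{-1}(0)$. The state space is $H=\bigoplus_{\gamma\in G}H_\gamma$. Here $H_\gamma$ is the $G$-invariant part of the Borel--Moore homology of $Z_\gamma$ in degree $N_\gamma$, and for $N_\gamma=2$ the fundamental class is factored out. The sectors with $N_\gamma=0$ are one-dimensional and are called narrow. For $N_\gamma\ge2$ the space $H_\gamma$ is the $G$-invariant primitive cohomology of the hypersurface $\mbP Z_\gamma$ in a weighted projective space. The metric $\eta$ pairs $H_\gamma$ with $H_{\gamma^{-1}}$ by a non-zero multiple of the intersection form. The FJRW theory is a cohomological field theory with unit on $H$~\cite{KL20}. We denote its genus~$0$ correlators by~$\cor{\cdots}$.

For a reduced twist $\nu$ define $\phi_\nu\in H_{e^{2\pi i\nu}}$ by
$$
\phi_\nu:=\begin{cases}(-1)^{\dim V_\nu}[V_\nu],&\text{if $\nu$ is balanced},\\0,&\text{if $\nu$ is excessive},\end{cases}
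$$
and let $\Hinv$ be the span of these vectors. It contains the narrow sectors and, in particular, the unit $\phi_q$. The balanced twists in the sectors $\gamma$ and $\gamma^{-1}$ give the same subspaces $V_\nu$, and the primitive parts of their classes are rational Hodge classes. By the Hodge--Riemann relations, $\eta$ is nondegenerate on $\Hinv$.

\begin{remark}
The space $\Hinv$ consists exactly of the classes fixed by the monodromy of the coefficients~$c_m$. We will not use this, but here is the reason. The universal hypersurface in $\mbC^A\times\mbP V^\gamma$ is stratified by vector bundles over torus orbits, so its Borel--Moore homology of lowest weight is spanned by the closures of the strata. By Deligne's theorem on invariant cycles, their restrictions to a general fibre span the invariant classes. Modulo the classes coming from $\mbP V^\gamma$, these restrictions are combinations of coordinate subspaces lying in $\mbP Z_\gamma$.
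\end{remark}

Let $\{\phi_a\}$ and $\{\phi^a\}$ be dual bases of $H$. For a formal point $\tau\in H[z]$ set
\begin{align*}
\mcJ(\tau):=&\,z\phi_q+\tau(z)+\sum_{n\ge2}\sum_a\frac1{n!}\cor{\frac{\phi^a}{z-\psi},\tau(-\psi)^{\otimes n}}\phi_a,\\
S_\tau(\phi):=&\,\phi+\sum_{n\ge1}\sum_a\frac1{n!}\cor{\frac{\phi^a}{z-\psi},\phi,\tau(-\psi)^{\otimes n}}\phi_a.
\end{align*}
For Laurent series with coefficients in $H$ we write $(f,f'):=\eta(f(z),f'(-z))$. The string equation, the dilaton equation and the topological recursion relations imply the following~\cite{Giv04}. The image of the differential of $\mcJ$ at $\tau$ is $S_\tau(H[z])$. If $t\in H$ is the coefficient of $z^{-1}$ in $S_\tau(\phi_q)$, then
\begin{gather}\label{eq:properties of S}
S_\tau=S_t,\qquad(S_t\phi,S_t\phi')=\eta(\phi,\phi'),\qquad z\frac{\partial}{\partial t_a}S_t(\phi)=S_t(\phi_a*_t\phi),
\end{gather}
where $*_t$ is the product of the FJRW Frobenius manifold.

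\subsection{B-model}\label{subsection:B-model}

Denote by $y^\nu$, $\nu\in\Lambda$, the characters of the torus $T:=\operatorname{Spec}\mbC[\Lambda]$, and let $u_j:=y^{e_j}$. Define
$$
Y:=\operatorname{Spec}\mbC[P],\qquad W^\vee:=-\sum_{j=1}^Nu_j,\qquad\omega_\nu:=y^\nu\frac{du_1}{u_1}\wedge\cdots\wedge\frac{du_N}{u_N}.
$$
The substitution $y^\mu=\prod_{m\in A}y_m^{m\cdot\mu}$ presents $Y$ as a quotient of $\mbC^A$ by a diagonalizable group. It turns $-W^\vee$ into the polynomial whose matrix of exponents is the transpose of the rectangular matrix of exponents of $W$. The sign can be removed by a translation of~$T$.

Choose a regular triangulation of the convex hull of $A$ with vertices in $A$. The cones over its simplices define a toric orbifold $X$ with a projective birational map to $Y$. The form $\omega_\nu$ has order $m\cdot\nu-1$ along the divisor corresponding to a ray $m$. Hence $\omega_q$ is a volume form on $X$, and $H^0(X,\Omega^N)=\mbC[P]\,\omega_q$ has the basis $\omega_\nu$, where $\nu$ runs over all twists.

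\begin{lemma}\label{lemma:compact}
We have $|\mu|>0$ for all $\mu\in P\setminus\{0\}$. The critical locus of $W^\vee$ on $X$ is compact.
\end{lemma}
\begin{proof}
Let $\mu_{i_1}\le\mu_{i_2}\le\cdots$ be the negative coordinates of $\mu$. The polynomial $W$ vanishes on $\mbC^{\{i_1,\ldots,i_k\}}$. By $(*)$ we can successively choose distinct indices $j_k\notin\{i_1,\ldots,i_k\}$ such that $W$ contains the product of $x_{j_k}$ and a monomial in $x_{i_1},\ldots,x_{i_k}$. The latter monomial has degree at least $2$, so $\mu_{j_k}\ge-2\mu_{i_k}$. This proves the first claim.

The orbits of the cones which meet the interior of the support of the fan form a fibre of the map $X\to Y$. So it is enough to exclude critical points on the orbit of a cone $\sigma$ lying in the boundary. Let $m^1,\ldots,m^r\in A$ be its rays, which we regard as monomials. If a variable $x_j$ occurs in none of them, then $u_j\frac{\partial W^\vee}{\partial u_j}=-u_j$ does not vanish on the orbit. So assume that all the variables occur. Call $x_j$ \emph{private} for $m^i$ if it has exponent $1$ in $m^i$ and does not occur in the other rays. In an orbifold chart we have $u_j=\chi_j\prod_i\xi_i^{m^i_j}$, where $\chi_j$ is invertible and $\xi_1=\cdots=\xi_r=0$ is the orbit. On the orbit $\frac{\partial W^\vee}{\partial\xi_i}=-\sum\chi_j$, where the sum is over the variables private for $m^i$. It remains to find a ray with exactly one private variable. Suppose that there is none.

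Choose $\nu\in\mbQ^N\setminus\{0\}$ which is non-negative on $A$ and vanishes on $\sigma$. Since all the variables occur in $\sigma$, it has a negative coordinate. Rescale it so that the smallest coordinate of $v:=\nu+q$ is zero. Then $m\cdot v\ge1$ on $A$, with equality for the rays of $\sigma$. Hence $v_j\le1$ for all $j$. Let $I_0:=\{j\mid v_j=0\}$ and $I_1:=\{j\mid v_j=1\}$. By $(*)$ we have $|I_1|\ge|I_0|>0$. A ray containing a variable $x_j$, $j\in I_1$, is the product of $x_j$ and variables from $I_0$.

Let $I_1'\subset I_1$ consist of the variables which occur in only one ray. They are private, so the ray of each $j\in I_1'$ has a second private variable $i(j)\in I_0$, and the map $j\mapsto i(j)$ is injective. Put $k:=|I_1\setminus I_1'|$. The remaining variables of $I_1$ occur in at least $2k$ rays. These rays are linearly independent and involve only the variables from $(I_0\setminus i(I_1'))\cup(I_1\setminus I_1')$, of which there are at most $2k$. They are also orthogonal to $\nu$, and $\nu_j\ne0$ for $j\in I_1$. This forces $k=0$. Then $j\mapsto i(j)$ is a bijection from $I_1$ to $I_0$, and the ray of $j$ is $x_jx_{i(j)}$. Such monomials were excluded.
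\end{proof}

Consider a formal deformation $F=W^\vee+g$, where $g=\sum_as_ay^{\mu_a}$ and $\mu_a\in P$. The operator $Q_F:=\overline\partial+z\partial+dF\wedge$ acts on smooth forms on $X$ with coefficients in $\mbC[[z,s]]$. Outside the critical locus there is a smooth $(1,0)$-vector field $v$ with $v(W^\vee)=1$, and the anticommutator of $Q_F$ with the contraction by $v$ is invertible. So the complex is acyclic there and, by Lemma~\ref{lemma:compact}, the inclusion of compactly supported forms is a quasi-isomorphism. As in~\cite{LLS13}, define the \emph{higher residue pairing} by
$$
K_F(\omega,\omega'):=\kappa\int_X\omega^c(z)\wedge\omega'(-z),\qquad\omega,\omega'\in H^0(X,\Omega^N)[z][[s]],
$$
where $\omega^c$ is a compactly supported form $Q_F$-cohomologous to $\omega$. The constant $\kappa\ne0$ will be fixed in Proposition~\ref{proposition:pairing}. We write $K:=K_{W^\vee}$. Multiplication by $e^{g/z}$ intertwines $Q_F$ and $Q_{W^\vee}$ and preserves supports, so
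\begin{gather}\label{eq:flatness}
K_F(\omega,\omega')=K(e^{g/z}\omega,e^{g/z}\omega').
\end{gather}

Define the \emph{Brieskorn lattice} $\mcH_F$ as the quotient of $H^0(X,\Omega^N)[z][[s]]$ by the radical of $K_F$. By~\eqref{eq:flatness}, the Gauss--Manin operators $z\nabla_{\partial/\partial s_a}=z\frac{\partial}{\partial s_a}+y^{\mu_a}$ act on it. Define the \emph{local algebra}~$\mcA_F$ as the quotient of $\mbC[P][[s]]$ by the ideal of those $h$ for which $K_F(h\omega_q,\cdot)$ vanishes at $z=0$. If $Y=\mbC^N$, these are the usual objects of Saito's theory. All of them are graded by $\deg y^\nu=\deg\omega_\nu=|\nu|$, $\deg z=1$ and $\deg s_a=1-|\mu_a|$.

Let $\zeta\in\mcH_F$ be homogeneous, let $t_a(s)$ be homogeneous coordinates, and write $\nabla_a:=\nabla_{\partial/\partial t_a}$. We say that $\zeta$ is a \emph{primitive form} with the \emph{flat coordinates} $t_a$ if the elements $z\nabla_a\zeta$ form a basis of $\mcH_F$ and
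\begin{gather}\label{eq:primitive form}
z\nabla_0\zeta=\zeta,\qquad K_F(z\nabla_a\zeta,z\nabla_b\zeta)=\eta_{ab},\qquad z\nabla_a(z\nabla_b\zeta)=\sum_cc_{ab}^c(t)\,z\nabla_c\zeta,
\end{gather}
where the $\eta_{ab}$ are constants and the $c_{ab}^c$ do not depend on $z$. These are Saito's conditions written in flat coordinates. The Saito Frobenius manifold has the metric $\eta_{ab}$ and the structure constants~$c_{ab}^c$. Setting $z=0$, one sees that its product is the product of the functions $\frac{\partial F}{\partial t_a}$ in $\mcA_F$.

From now on $\phi_a=\phi_{\nu_a}$ denotes a basis of $\Hinv$ given by balanced twists $\nu_a=q+\mu_a$, with $\mu_0=0$, and $\phi^a$ denotes the dual basis of $\Hinv$. Here is our main result.

\begin{theorem}\label{theorem:main}
Let $(W,G)$ be any pair as above, and let $F=W^\vee+\sum_as_ay^{\mu_a}$.
\begin{enumerate}
\item The subspace $\Hinv$ is a Frobenius submanifold of the FJRW Frobenius manifold of $(W,G)$.
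\item The deformation $F$ is miniversal: the functions $y^{\mu_a}$ form a basis of $\mcA_F$ over $\mbC[[s]]$, and the forms $\omega_{\nu_a}$ form a basis of $\mcH_F$ over $\mbC[z][[s]]$.
\item There is a primitive form $\zeta=\omega_q+O(s)$ with flat coordinates $t_a=s_a+O(s^2)$ such that the map $s\mapsto\sum t_a(s)\phi_a$ is an isomorphism of the Saito Frobenius manifold onto $\Hinv$.
\end{enumerate}
\end{theorem}


\section{Extended FJRW theory}\label{section:extended}

For a twist $\nu$ define
$$
\Gamma_\nu(z):=\prod_{j=1}^N\frac{\prod_{0<b<\nu_j}bz}{\prod_{\nu_j\le b<0}bz},
$$
where in the $j$-th factor $b$ runs over $\nu_j+\mbZ$. This is a non-zero multiple of $z^{|\nu|-|\onu|}$. Define two $\mbC[z^{\pm1}]$-linear maps on $\mbC[P][z^{\pm1}]$ by
$$
\red(y^{\nu-q}):=\Gamma_\nu(z)\,y^{\onu-q},\qquad\Phi(y^{\nu-q}):=\Gamma_\nu(z)\,\phi_{\onu}.
$$
We write $[\,\cdot\,]_+$ for the part of a series with non-negative powers of $z$. The goal of this section is the following theorem.

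\begin{theorem}\label{theorem:I-function}
A genus~$0$ descendent correlator vanishes if one of its insertions is orthogonal to $\Hinv$ and the others belong to $\Hinv$. For any $g\in\mbC[P][z][[s]]$ vanishing at $s=0$, the series $\mcI_g:=z\Phi(e^{g/z})$ satisfies
$$
\mcI_g=\mcJ(\tau),\qquad\text{where}\quad\tau=[\mcI_g]_+-z\phi_q.
$$
\end{theorem}

Before the proof we introduce the extended theory and establish a wall-crossing formula for it.

\subsection{The extended Witten class}\label{subsection:class}

Let $\pi\colon C\to S$ be a family of nodal curves of genus~$0$ over a smooth variety, with markings $p_0,\ldots,p_n$ in the smooth locus. The markings may coincide, and the curves need not be stable. We assume that, locally on $S$, the smoothing parameters of the nodes which are not identically zero are part of a system of coordinates. All the families used below have this property.

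A \emph{test cycle} in the sector $\gamma$ is a pair $\alpha=(R,a)$, where $R$ is a smooth variety with a proper map to $Z_\gamma$ and $a\in H^*(R)$. It defines a Borel--Moore class on $Z_\gamma$. Every element of $H_\gamma$ arises in this way from a resolution of $Z_\gamma$; compare~\cite{CKL18}. Let each marking $p_i$ carry either a twist $\nu_i$ or a test cycle $(R_i,a_i)$ in a sector $\gamma_i$. In the second case we require $p_i$ to be disjoint from the other markings, and we define $\nu_i\in[0,1)^N$ by $e^{2\pi i\nu_i}=\gamma_i$.

A spin structure consists of an orbifold structure of order $|G|$ at the nodes, line bundles $L_1,\ldots,L_N$, and isomorphisms
$$
\bigotimes_jL_j^{\otimes m_j}\cong\omega_{\log}^{\otimes m\cdot q}\Big(-\sum_i(m\cdot\nu_i)p_i\Big),\qquad m\in\Lambda^\vee,
$$
multiplicative in $m$, where $\omega_{\log}=\omega_\pi(\sum p_i)$. This amounts to choosing roots of several line bundles. A spin structure exists if and only if the vector of degrees $(n-1)q-\sum\nu_i$ is integral. In this case the reduced moduli stack $\widetilde S$ of spin structures is smooth and has the coarse space~$S$~\cite{Chi08}. In particular, $H^*(\widetilde S,\mbC)=H^*(S,\mbC)$.

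If $x=(x_1,\ldots,x_N)$ is a section of $\mcE:=\bigoplus L_j$, then $W(x)$ is a meromorphic section of $\omega_\pi$. It has no pole at a marking with a twist. This is exactly the meaning of the inequalities $m\cdot\nu_i>0$. At a marking with a test cycle it has at most a simple pole. After passing to a finite \'etale cover $S'\to\widetilde S$, the section has a value $x(p_i)\in V^{\gamma_i}$ at such a marking, and the residue is $W(x(p_i))$.

Let $\mcX$ be the stack over $S'\times\prod R_i$ which parametrizes the sections $x$ such that $x(p_i)$ is the image of the given point of $R_i$. It has the relative perfect obstruction theory $R\pi_*\mcE'$, where $\mcE'\subset\mcE$ is the subsheaf of sections with zero values. As in~\cite{CLL15}, consider the cosection
$$
H^1(\mcE')\to H^1(\omega)=\mbC,\qquad\dot x\mapsto\sum_j\frac{\partial W}{\partial x_j}(x)\,\dot x_j.
$$
It descends to the absolute obstruction sheaf. Indeed, for a first order deformation of a point of the base choose local extensions $x^{(k)}$ of $x$ with the prescribed values. The cosection takes the obstruction cocycle $x^{(k)}-x^{(l)}$ to the coboundary $W(x^{(k)})-W(x^{(l)})$, and $R^1\pi_*\omega_\pi$ is locally free. By Serre duality the cosection vanishes only if $dW(x)=0$, that is, only if $x=0$. This locus is proper over $S$. So, using the cosection localized virtual class of~\cite{KL13}, we can define the \emph{extended Witten class}
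\begin{gather}\label{eq:class}
c_C:=\frac{(-1)^{\chi(\mcE)}}{\deg(S'/S)}\,\mathrm{pr}_*\Big(\prod a_i\cap[\mcX]^{\mathrm{vir}}_{\mathrm{loc}}\Big)\in H^*(S,\mbC).
\end{gather}
We set $c_C:=0$ if there is no spin structure. The class has the following properties.
\begin{itemize}
\item[(i)] It commutes with pull-backs of families, by the compatibility of localized classes with Gysin maps~\cite{KL13,CKL17}. For a $\mbC^*$-equivariant family it is an equivariant class.
\item[(ii)] A marking with the twist $q$ can be erased. A reduced twist $\nu$ at a marking disjoint from the others is equivalent to the test cycle $(V_\nu,(-1)^{\#\{j\mid\nu_j=1\}})$.
\item[(iii)] For the universal curve over $\oM_{0,n+1}$ and test cycles representing elements of $H$, the class~$c_C$ is the FJRW class of these elements. In particular, a balanced twist $\nu$ gives the insertion~$\phi_\nu$.
\end{itemize}
Property (ii) is clear, and property (iii) restates the definition in~\cite[Section~4]{KL20}. There the space of all sections is the zero locus of a section $\mathbf s$ of a vector bundle on a smooth stack $M$. This stack maps smoothly to $\prod V^{\gamma_i}$, and the bundle has a cosection $\sigma$ with $\sigma(\mathbf s)=\sum_iW(x(p_i))$. One pulls back the product of the insertions to $M$, applies the localized Gysin map $\mathbf s^!_\sigma$, and pushes forward with the normalization of~\eqref{eq:class}. The map $\mathbf s^!_\sigma$ is defined by lifting a cycle to the blow-up of the zero locus of $\sigma$, and it does not depend on the lift~\cite[Section~3.1]{KL20}. Lifting through the smooth stack $M\times_{\prod V^{\gamma_i}}\prod R_i$ and using the projection formula, we get~\eqref{eq:class}. The class which is factored out when $N_\gamma=2$ contributes nothing: it pulls back to the divisor of the function $\sigma(\mathbf s)$, for which the two terms in the definition of $\mathbf s^!_\sigma$ cancel.

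The next lemma describes a collision of markings. It generalizes the descent property of the $r$-spin class~\cite{JKV01}.

\begin{lemma}\label{lemma:tail}
Let $\mbC^*$ act trivially on $S$ and non-trivially on the fibres of a $\mbP^1$-bundle $E\to S$, with the fixed sections $p$ and $p'$. Let the markings $p_i$, $i\in B$, all coincide with $p$. Put $\nu:=q+\sum_{i\in B}(\nu_i-q)$, and let $z$ be the equivariant Chern class of the tangent line at $p$.
\begin{enumerate}
\item Let $C$ be obtained by gluing $p'$ to a marking of a family $C'$, which has the trivial action and carries the remaining markings. Then $c_C=\Gamma_\nu(z)\,c_{C'}$, where the glued marking of $C'$ has the twist $\onu$.
\item Let $S$ be a point and $C=E$, with a test cycle at $p'$. Then $c_C$ is $\Gamma_\nu(z)$ times the non-equivariant class of the same curve with the twist $\onu$ at $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
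After a finite cover of $\mbC^*$ the action lifts to $\mcX$ and preserves the cosection. By~\cite{CKL17}, the localized class of $\mcX$ is the localized class of the fixed locus divided by the Euler class of the moving part of $R\pi_*\mcE$.

Let $\xi$ be a coordinate on a fibre of $E$ with a zero at $p$ and a pole at $p'$. The eigensections of $L_j$ are $\xi^b(d\xi/\xi)^{q_j}$, where $b\in\nu_j+\mbZ$. Such a section spans a line with the Chern class $-bz$. It is regular at $p$ if $b\ge\nu_j$, and at $p'$ if $b\le0$. Therefore $H^0(E,L_j)$ has the weights $-bz$ with $\nu_j\le b\le0$, and $H^1(E,L_j)$ has the weights $-bz$ with $0<b<\nu_j$. The terms with $b\ne0$ form the moving part. Together with the sign in~\eqref{eq:class} they contribute $\Gamma_\nu(z)$.

The value $b=0$ occurs exactly when $\nu_j\in\mbZ_{\le0}$. Consider the normalization sequence in case~(1). If $\nu_j\notin\mbZ$, the fixed part of the cohomology of $L_j$ is the cohomology of $L_j|_{C'}$. If $\nu_j\in\mbZ_{\le0}$, the same is true, because any value at the node extends to $E$. If $\nu_j\in\mbZ_{>0}$, we get the cohomology of the subsheaf of $L_j|_{C'}$ of sections vanishing at the node. In each case this is the bundle on $C'$ with the twist $\onu_j$. So the fixed locus and its obstruction theory are those of $C'$. The cosections also agree: an obstruction can be represented by principal parts at general points of $C'$, and then both are the same sum of residues.

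In case (2) the fixed locus is the preimage of $V_{\onu}$ in $R$. The fixed obstructions are the cocycles $\dot x_j(d\xi/\xi)^{q_j}$ with $\onu_j=1$, and the cosection is $\sum\frac{\partial W}{\partial x_j}\dot x_j$. These data depend only on $\onu$, and for $\nu=\onu$ there is no moving part.
\end{proof}

\subsection{Wall-crossing}

Let $w\in(0,1]^n$, and write $w(B):=\sum_{i\in B}w_i$. Assume that $\sum w_i>1$ and that $w(B)\ne1$ when $|B|\ge2$. Let $\oM_w$ be the Hassett space of genus~$0$ curves in which $p_0$ has the weight $1$ and $p_i$ has the weight $w_i$~\cite{Has03}. The markings $p_i$, $i\in B$, may coincide if $w(B)\le1$. For a test cycle $\alpha$ define the \emph{extended correlators}
$$
\cor{\alpha\psi^k,z^{d_1}y^{\mu_1},\ldots,z^{d_n}y^{\mu_n}}_w:=\int_{\oM_w}c_C\,\psi_0^k\prod_{i=1}^n(-\psi_i)^{d_i},
$$
where $p_0$ carries $\alpha$ and $p_i$ carries the twist $q+\mu_i$, for arbitrary $\mu_i\in P$. Extend them multilinearly to $\mbC[P][z]$. We omit the index $w$ if all the weights are $1$.

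\begin{proposition}\label{proposition:wall-crossing}
Let $n\ge2$ and $g_1,\ldots,g_n\in\mbC[P][z]$. For a non-empty set $B\subset\{1,\ldots,n\}$ put $\tau_B:=\big[z^{1-|B|}\red\big(\prod_{i\in B}g_i\big)\big]_+$. Then
\begin{gather}\label{eq:wall-crossing}
\cor{\alpha\psi^k,g_1,\ldots,g_n}_w=\sum_{w(B_1),\ldots,w(B_l)\le1}\cor{\alpha\psi^k,\tau_{B_1},\ldots,\tau_{B_l}},\\
\label{eq:last chamber}
\Coef_{z^{-k-1}}\,\ell_\alpha\big(z^{1-n}\red(g_1\cdots g_n)\big)=\sum_{l\ge2}\cor{\alpha\psi^k,\tau_{B_1},\ldots,\tau_{B_l}}.
\end{gather}
Both sums are over unordered partitions $\{1,\ldots,n\}=B_1\sqcup\cdots\sqcup B_l$, and $\ell_\alpha$ is the $\mbC[z^{\pm1}]$-linear function with $\ell_\alpha(y^\mu):=\cor{\alpha,y^\mu,1}$.
\end{proposition}
\begin{proof}
Consider two weights $w^+$ and $w^-$ separated by a single wall $w(B)=1$, with $w^-(B)<1$. Let $Z\subset\oM_{w^-}$ be the locus where the markings of $B$ coincide. It is a Hassett space $\oM_{w'}$ in which $B$ is replaced by one marking of weight $1$. Let $\Theta$ be the tangent line at this marking, and $\psi=-c_1(\Theta)$. The normal bundle of $Z$ is $\Theta^{\oplus(|B|-1)}$, and $\oM_{w^+}$ is the blow-up of $\oM_{w^-}$ along~$Z$~\cite{Has03}.

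Let $S$ be the blow-up of $\oM_{w^-}\times\mbP^1$ along $Z\times\{0\}$, and let $D$ be the exceptional divisor. Let $\mbC^*$ act on $\mbP^1$ with the tangent weight $\lambda$ at $0$. Pull back the universal curve to $S$, and blow it up along the common image of $D$ under the markings of $B$. We get an equivariant family of nodal curves, and all the markings lift to its smooth locus. There are three fixed components in $S$.
\begin{itemize}
\item $\oM_{w^-}\times\{\infty\}$, with the normal weight $-\lambda$, carries its universal curve.
\item The strict transform $\oM_{w^+}$ of $\oM_{w^-}\times\{0\}$ carries its universal curve. Its normal bundle has the Euler class $\lambda-[D\cap\oM_{w^+}]$.
\item A copy of $Z$ carries the family of Lemma~\ref{lemma:tail}(1), with $z=-\psi-\lambda$. Its normal bundle has the Euler class $\lambda z^{|B|-1}$.
\end{itemize}
On the last component $-\psi_i=z$ for $i\in B$. The equivariant integral over $S$ is a polynomial in~$\lambda$. So the coefficient of $\lambda^{-1}$ in the Atiyah--Bott formula is zero. The coefficient of $\lambda^0$ in $(-\psi-\lambda)^d$ is $(-\psi)^d$ for $d\ge0$ and zero for $d<0$. We obtain
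\begin{gather}\label{eq:one wall}
\cor{\alpha\psi^k,g_1,\ldots,g_n}_{w^-}-\cor{\alpha\psi^k,g_1,\ldots,g_n}_{w^+}=\cor{\alpha\psi^k,\tau_B,(g_i)_{i\notin B}}_{w'}.
\end{gather}

The same construction applies to $B=\{i\}$ with $w_i=1$. Then the second component is empty, and we see that $g_i$ can be replaced by $\tau_{\{i\}}$. This proves~\eqref{eq:wall-crossing} for $w=(1,\ldots,1)$. Now decrease the weights, crossing one wall at a time. By induction on $n$, the right-hand side of~\eqref{eq:one wall} is the sum over those admissible partitions which have $B$ as a block. This proves~\eqref{eq:wall-crossing} in general.

Finally, choose $w$ with $w(B)\le1$ for all proper subsets $B$. Then $\oM_w=\mbP U$, where $U=\{\xi\in\mbC^n\mid\sum\xi_i=0\}$. Consider the equivariant family $\mbP^1\times U\to U$ with $p_0=\infty$ and $p_i=\xi_i$. We have $H^*_{\mbC^*}(U)=\mbC[z]$, where $z=\psi_0=-\psi_i$ restricts to the hyperplane class of $\mbP U$. Restricting to the origin and using Lemma~\ref{lemma:tail}(2), we find that the integrand is $z^k\ell_\alpha(\red(g_1\cdots g_n))$. Its integral over $\mbP U$ is its coefficient of $z^{n-2}$. So~\eqref{eq:last chamber} follows from~\eqref{eq:wall-crossing}.
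\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:I-function}]
Call an insertion reduced if it is a $\mbC[z]$-linear combination of monomials~$y^{\nu-q}$ with reduced $\nu$. Suppose that $\ell_\alpha$ vanishes on such insertions. Then all correlators $\cor{\alpha\psi^k,g_1,\ldots,g_n}$ with reduced $g_i$ vanish. This follows from~\eqref{eq:last chamber} by induction on $n$, because $\tau_{\{i\}}=g_i$ and all the $\tau_B$ are reduced.

We use this twice. For reduced twists $\nu,\nu'$ with $\nu+\nu'\in\mbZ^N$, the extended Witten class on~$\oM_{0,3}$ with the twists $\nu,\nu',q$ has the complex degree $|\nu+\nu'|-N$. This is positive if $\nu$ is excessive. So we can take $\alpha=(V_\nu,1)$. By (ii) and the symmetry of the markings, any descendent correlator of reduced twists vanishes if one of the twists is excessive.

Next let $\alpha$ represent a vector orthogonal to $\Hinv$. Then $\ell_\alpha(y^{\nu-q})$ vanishes for balanced $\nu$ by~(iii), and for excessive $\nu$ by the same count of degrees. This proves the first claim of the theorem. In particular, $\mcJ(\tau)$ takes values in $\Hinv$.

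Now take $\alpha=\phi_a$. By (iii) and the vanishing for excessive twists, we can replace $\red$ by $\Phi$ in~\eqref{eq:last chamber}, replace $\ell_\alpha$ by $\eta(\phi_a,\cdot)$, and read the right-hand side as a sum of FJRW correlators. Put $g_i=g$, divide by $n!$ and sum over $n\ge2$. We obtain that $\mcJ(\tau)$ and $\mcI_g-z\phi_q-\Phi(g)$ have the same negative part. By Lemma~\ref{lemma:tail}(2), $\eta(\phi_a,\Phi(y^\mu))$ is an equivariant class of a point, so it is a polynomial in $z$. Hence $\Phi(g)$ has no negative part, and the theorem follows.
\end{proof}

Differentiating the formula of Theorem~\ref{theorem:I-function} with respect to $g$, we get
\begin{gather}\label{eq:tangent}
\Phi(e^{g/z}h)\in S_\tau\big(\Hinv[z][[s]]\big)\qquad\text{for all }h\in\mbC[P][z][[s]].
\end{gather}


\section{The higher residue pairing}\label{section:pairing}

In this section we show that the map $\Phi$ also computes the pairing of the B-model.

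\begin{proposition}\label{proposition:pairing}
For a unique non-zero value of the constant $\kappa$ we have
$$
K(h\omega_q,h'\omega_q)=(\Phi(h),\Phi(h')),\qquad h,h'\in\mbC[P].
$$
\end{proposition}

In particular, the B-model does not depend on the triangulation. We need two lemmas. For a $T$-invariant open set or a $T$-orbit $U\subset X$, let $\mbH^*(U)$ be the hypercohomology of the complex of algebraic orbifold forms on $U$ with the differential $D:=d+dW^\vee\wedge$. The finite group $\{u_1=\cdots=u_N=1\}\subset T$ acts on this complex. Its character group is $\Lambda/\mbZ^N=G$, so $\mbH^*(U)=\bigoplus_{\gamma\in G}\mbH^*(U)_\gamma$. The form $\omega_\nu$ belongs to the sector $e^{2\pi i\nu}$. Let $\theta_j$ be the vector field $u_j\frac{\partial}{\partial u_j}$, so that $\theta_j(y^\nu)=\nu_jy^\nu$.

\begin{lemma}\label{lemma:sectors}
Let $X_\gamma\subset X$ be the open set where $u_j\ne0$ for all $j$ with $\gamma_j\ne1$. Then the restriction $\mbH^*(X)_\gamma\to\mbH^*(X_\gamma)_\gamma$ is an isomorphism.
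\end{lemma}
\begin{proof}
We invert the functions $u_j$ one at a time. It is enough to show that on each affine toric chart the $\gamma$-sector of the complex $\Omega^\bullet[u_j^{-1}]/\Omega^\bullet$ is acyclic. The anticommutator of $D$ with the contraction by $\theta_j$ is $\mathrm{Lie}_{\theta_j}-u_j$. On this sector the first summand is diagonalizable with non-integral eigenvalues. The second one raises the eigenvalue by $1$ and is locally nilpotent. So an invertible operator is homotopic to zero.
\end{proof}

\begin{lemma}\label{lemma:excessive}
If $\nu$ is an excessive twist, then $\omega_\nu$ is zero in $\mbH^N(X)$.
\end{lemma}
\begin{proof}
Let $I_0$, $I_1$ and $I_*$ be the sets of indices with $\nu_j=0$, $\nu_j=1$ and $0<\nu_j<1$, and let $k:=|I_1|>|I_0|$. By Lemma~\ref{lemma:sectors} we may work on $X_\gamma$, where $\gamma=e^{2\pi i\nu}$. Every ray $m$ of its fan is supported in $I_0\cup I_1$, and the set $A_m:=\{j\in I_1\mid m_j>0\}$ is non-empty. For $B\subset I_1$ put
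$$
\beta_B:=y^{\nu-\sum_{j\in I_1}e_j}\bigwedge_{j\notin I_1}\frac{du_j}{u_j}\wedge\bigwedge_{j\in I_1\setminus B}du_j.
$$
Then $\beta_\emptyset=\pm\omega_\nu$ and $D\beta_B=\sum_{j\in B}\pm\beta_{B\setminus\{j\}}$. So these forms span the augmented chain complex of the simplex with the vertex set $I_1$. The first factor of $\beta_B$ is invertible on $X_\gamma$. Hence $\beta_B$ is regular on the affine chart $U_\sigma$ of a cone $\sigma$, provided that $B$ contains none of the sets $A_m$ with $m$ a ray of $\sigma$. Such sets $B$ form a simplicial complex $\Delta_\sigma$. We claim that
\begin{gather}\label{eq:connectivity}
\widetilde H_i(\Delta_\sigma)=0\qquad\text{for }i<k-\dim\sigma-1.
\end{gather}
Indeed, consider the quotient of the chain complex of the simplex by that of $\Delta_\sigma$. By inclusion and exclusion it has a right resolution with $\dim\sigma$ terms. Each term is a sum of complexes spanned by all the sets $B$ which contain a fixed union of the sets $A_m$. Such a complex is either acyclic or concentrated in the top degree $k-1$. So the quotient has no homology in degrees less than $k-\dim\sigma$, which gives~\eqref{eq:connectivity}.

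Let $U\subset X_\gamma$ be the union of the charts $U_\sigma$ with $\dim\sigma<k$. Then $\mbH^*(U)$ is computed by the double complex with the terms $\prod_{\sigma_0\supsetneq\cdots\supsetneq\sigma_i}H^0(U_{\sigma_i},\Omega^\bullet)$ and the differentials $\delta$ and $D$. We successively choose cochains $b_i$, whose value on $(\sigma_0,\ldots,\sigma_i)$ is an $i$-chain of $\Delta_{\sigma_i}$, such that $Db_0=\omega_\nu$ and $Db_i=\delta b_{i-1}$. This is possible by~\eqref{eq:connectivity}, since the right-hand side is an $(i-1)$-cycle of $\Delta_{\sigma_i}$ and $\dim\sigma_i\le k-1-i$. The process terminates, and so $\omega_\nu$ is zero in $\mbH^N(U)$.

Now add the remaining orbits $O$ of $X_\gamma$ one by one, in the order of increasing codimension $c\ge k$. By the Gysin sequence, the restriction map on $\mbH^N$ is injective at each step if $\mbH^{N-2c}(O)=0$. The restriction of $-W^\vee$ to $O$ is a sum of at least $|I_*|$ independent characters. The K\"unneth formula on a finite cover of $O$ gives $\mbH^i(O)=0$ for $i<|I_*|$. It remains to note that $N-2c\le|I_*|+|I_0|-k<|I_*|$.
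\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:pairing}]
We show that both sides, regarded as pairings $K'$ of the forms $\omega_\nu$, have the following properties.
\begin{itemize}
\item[(a)] The elements $\omega_{\nu+e_j}-\nu_jz\omega_\nu$ with $\nu_j\ne0$ lie in the left and the right radicals.
\item[(b)] So do the forms $\omega_\nu$ with excessive $\nu$.
\item[(c)] $K'(\omega_\nu,\omega_{\nu'})$ is a multiple of $z^{|\nu+\nu'|-N}$, and it vanishes unless $\nu+\nu'\in\mbZ^N$.
\item[(d)] $K'(\omega_{\nu+\mu},\omega_{\nu'})-K'(\omega_\nu,\omega_{\nu'+\mu})\in z\mbC[z]$ for $\mu\in P$.
\item[(e)] $K'(\omega_{\rho-q},\omega_q)\ne0$.
\end{itemize}
These properties determine $K'$ up to a non-zero factor. Indeed, we can pass from $\nu$ to $\onu$ through twists, first raising the negative coordinates and then lowering the large ones. So, by (a) and~(b), it is enough to consider balanced $\nu$ and $\nu'$. By (c) we may assume that $\nu+\nu'\in\mbZ^N$. Then $|\nu+\nu'|=N$, and the pairing is a constant. By (d) it equals $K'(\omega_{\nu+\nu'-q},\omega_q)$, and by (a) this is $\Gamma_{\nu+\nu'-q}\,K'(\omega_{\rho-q},\omega_q)$.

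For the right-hand side, (a), (b) and (c) follow from the definition of $\Phi$. By~\eqref{eq:tangent} and~\eqref{eq:properties of S}, the series $(\Phi(e^{g/z}h),\Phi(e^{g/z}h'))$ has no negative powers of $z$. For $g=sy^\mu$ its term linear in $s$ gives~(d). Finally, $\eta(\phi_{\rho-q},\phi_q)=1$, because in the corresponding three-point correlator all the bundles $L_j$ are $\mcO(-1)$.

Consider the left-hand side. Let $\mcG^*$ be the hypercohomology of $(\Omega^\bullet_X[z],zd+dW^\vee\wedge)$. It is a graded $\mbC[z]$-module, and $\mcG^*/(z-1)\mcG^*=\mbH^*(X)$. The construction of Section~\ref{subsection:B-model} defines $K$ on the whole of $\mcG^N$. The differential of the contraction of $\omega_\nu$ by $\theta_j$ is $\nu_jz\omega_\nu-\omega_{\nu+e_j}$, which gives~(a). By Lemma~\ref{lemma:excessive}, an excessive form is a torsion element of $\mcG^N$, which gives (b). The elements of~$T$ which multiply all the $u_j$ by the same number $\lambda$ act on our construction, if we also multiply $z$ by $\lambda$ and the forms of holomorphic degree $p$ by $\lambda^{-p}$. This gives (c). At $z=0$ the operator $Q_{W^\vee}$ is $\mbC[P]$-linear, which gives (d).

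It remains to prove (e). The groups $H^i(X,\Omega^p)$ are finitely generated over $\mbC[P]$. By Lemma~\ref{lemma:compact}, the grading of $\mcG^*$ is therefore bounded below, and $\mcG^*/z\mcG^*$ is finite-dimensional. So $\mcG^*$ is finitely generated over $\mbC[z]$. Modulo $z$ our complex is a Koszul complex whose cohomology sheaves have compact support, and the pairing on its hypercohomology is perfect by Serre duality. By the five lemma the same is true modulo every power of $z$. Hence the radical of $K$ on $\mcG^N$ is the torsion submodule.

If $\gamma$ is narrow, then $X_\gamma=T$. By Lemma~\ref{lemma:sectors}, the space $\mbH^N(X)_\gamma$ is then spanned by the forms~$\omega_\nu$ with $e^{2\pi i\nu}=\gamma$, subject only to the relations $\omega_{\nu+e_j}=\nu_j\omega_\nu$. So it is one-dimensional, and each of these forms is non-zero in it. The pairing $K$ couples the sector $\gamma$ only with the sector $\gamma^{-1}$. Taking $\gamma=e^{2\pi iq}$, we obtain (e).
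\end{proof}


\section{Mirror symmetry as a consequence of the extended theory}\label{section:proof}

\subsection{Proof of Theorem~\ref{theorem:main}}

Part (1) follows from the first claim of Theorem~\ref{theorem:I-function} and the nondegeneracy of $\eta$ on $\Hinv$.

Take $g=\sum s_ay^{\mu_a}$. Let $\tau$ be as in Theorem~\ref{theorem:I-function}, and let $t=\sum t_a(s)\phi_a$ be the corresponding point in~\eqref{eq:properties of S}. Since $\Phi(y^{\mu_a})=\phi_a$, we have $t_a=s_a+O(s^2)$. By~\eqref{eq:tangent}, the formula
$$
\Psi(h\omega_q):=S_t^{-1}\Phi(e^{g/z}h)
$$
defines a $\mbC[z][[s]]$-linear map $\Psi\colon H^0(X,\Omega^N)[z][[s]]\to\Hinv[z][[s]]$. At $s=0$ it takes $\omega_{\nu_a}$ to~$\phi_a$, so the elements $\Psi(\omega_{\nu_a})$ form a basis of the target. By~\eqref{eq:flatness}, Proposition~\ref{proposition:pairing} and~\eqref{eq:properties of S},
$$
K_F(\omega,\omega')=(\Psi(\omega),\Psi(\omega')).
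$$
Hence the kernel of $\Psi$ is the radical of $K_F$, and the same is true at $z=0$. So $\Psi$ induces isomorphisms $\mcH_F\cong\Hinv[z][[s]]$ and $\mcA_F\cong\Hinv[[s]]$. This proves part (2).

The map $S_t\Psi$ takes $z\nabla_a$ to $z\frac{\partial}{\partial t_a}$. By~\eqref{eq:properties of S}, the map $\Psi$ takes it to $z\frac{\partial}{\partial t_a}+\phi_a*_t$. Put $\zeta:=\Psi^{-1}(\phi_q)$. Then
$$
\Psi(z\nabla_a\zeta)=\phi_a,\qquad\Psi\big(z\nabla_a(z\nabla_b\zeta)\big)=\phi_a*_t\phi_b.
$$
This gives~\eqref{eq:primitive form} with the metric and the structure constants of the FJRW theory. Finally, put $\deg\phi_\nu:=|\nu|$. The map $h\omega_q\mapsto\Phi(h)$ preserves degrees by the definition of $\Gamma_\nu$. So does $S_t$, because the class~\eqref{eq:class} with the twists $\nu_0,\ldots,\nu_n$ has the complex degree $\sum|\nu_i|-(n-1)|q|-N$. Hence $\zeta$ and $t_a$ are homogeneous of degrees $|q|$ and $1-|\mu_a|$, and the Euler vector fields agree. The theorem is proved.\qed

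\subsection{Answer to Question~\ref{question}}

The space $Y$ and the function $W^\vee$ were read off from the twists. To describe the rest of the B-model, give the weight $1$ to two markings and a very small weight to $n$ other markings. The resulting Hassett space is the Losev--Manin space~\cite{LM00}. Denote the extended correlators on it by $\cor{\,\cdot\,,\,\cdot\mid\cdots}$.

\begin{theorem}\label{theorem:answer}
Let $g=\sum s_ay^{\mu_a}$. The flat coordinates and the primitive form of Theorem~\ref{theorem:main} are given by
$$
t_a(s)=\sum_{n\ge1}\frac1{n!}\cor{\phi^a,1\mid g^{\otimes n}},\qquad
\zeta=e^{-g/z}\bigg(\omega_q+\sum_{n\ge1}\sum_a\frac1{n!}\cor{\frac{\phi^a}{z-\psi},1\,\Big|\,g^{\otimes n}}\omega_{\nu_a}\bigg).
$$
The second equality holds in $\mcH_F$ with $z$ inverted, in each order in $s$.
\end{theorem}
\begin{proof}
Apply~\eqref{eq:wall-crossing} to these weights and drop the excessive twists, as in the proof of Theorem~\ref{theorem:I-function}. We get
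$$
\phi_q+\sum_{n\ge1}\sum_a\frac1{n!}\cor{\frac{\phi^a}{z-\psi},1\,\Big|\,g^{\otimes n}}\phi_a=S_\tau(\phi_q).
$$
The coefficient of $z^{-1}$ on the right-hand side is $t$, and the whole right-hand side is $S_t\Psi(\zeta)$.
\end{proof}

The functions $s_a(t)$ asked for in~\cite{Bur20} are the inverse series of $t_a(s)$. Our formulas use a different moduli space from the one in~\cite{Bur20}, and they make no claim about the particular formula conjectured there for $E_6$ and $E_8$.


\section{Examples}\label{section:examples}

\subsection{Invertible polynomials}

Let $W$ be invertible and $G=G_W$. Then $P\cong\mbZ_{\ge0}^N$, $X=Y=\mbC^N$ and $W^\vee=-W^T$. By Theorem~\ref{theorem:main} the dimension of $\Hinv$ is the Milnor number of $W^T$, which equals $\dim H$~\cite{Kra09}. So we recover the genus~$0$ part of the known mirror theorem. For $W=x_1^3+x_2^3$ and $g=s_{0,0}+s_{1,0}y_1+s_{0,1}y_2+s_{1,1}y_1y_2$, the only non-linear term of $[\mcI_g]_+$ is
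$$
\frac{s_{1,1}^3}{3!\,z^2}\,\Gamma_{(4/3,4/3)}(z)\,\phi_q=\frac{s_{1,1}^3}{54}\,\phi_q.
$$
This agrees with the flat coordinates found in~\cite[Section~5.2]{Bur20}.

\subsection{A non-invertible polynomial}\label{subsection:example}

The polynomial~\eqref{eq:example} has $q=\frac1{16}(1,3,5)$ and $G_W\cong\mbZ_{16}$. For these weights the only monomials of the form $x_2^ax_j$ and $x_3^ax_j$ are $x_2^5x_1$ and $x_3^3x_1$. A nondegenerate polynomial must contain both, and by~\cite{KS92} an invertible one cannot. The mirror is the quotient of $\mbC^4$ by $\mbC^*$, acting with the weights $(-1,6,10,-15)$, with the function
$$
W^\vee=-y_1^{16}y_2y_3-y_2^5y_4^2-y_3^3y_4^2.
$$
The identity sector is the first cohomology of a curve, and the other sectors are narrow. So $\Hinv$ is the whole even part of $H$. Denote by $\phi_{[k]}$, $1\le k\le15$, the generator of the sector $e^{2\pi ikq}$.

The smallest positive values of $16|\mu_a|$ are $6,9,10,11$. Hence the Frobenius algebra at the origin needs at least four generators. The local algebra of a hypersurface singularity of corank at least $4$ has dimension at least $16$. Therefore this $15$-dimensional Frobenius manifold is not the Saito Frobenius manifold of any isolated hypersurface singularity.

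To illustrate Theorem~\ref{theorem:I-function}, take $g=sy^\mu$ with $\mu=\frac1{16}(12,4,-4)$. Then
$$
\mcI_g=z\phi_{[1]}+s\phi_{[13]}-3\,\frac{s^2}{2z}\,\phi_{[9]}-\frac{15}{16}\,\frac{s^3}{6z}\,\phi_{[5]}+O(s^4),
$$
so that $\cor{\phi_{[13]},\phi_{[13]},\phi_{[7]}}=-3$ and $\cor{\phi_{[13]},\phi_{[13]},\phi_{[13]},\phi_{[11]}}=-\frac{15}{16}$. In both correlators the bundle $L_3$ has non-zero sections.

\subsection{Homogeneous polynomials}

The FJRW classes are locally constant in families of nondegenerate polynomials, because the construction of Section~\ref{subsection:class} works with the coefficients of $W$ as additional parameters. The space $\Hinv$, on the other hand, can grow when some of the coefficients become zero. In the following case this gives the whole genus~$0$ theory.

\begin{corollary}\label{corollary:homogeneous}
Let $W$ be a nondegenerate homogeneous polynomial of degree $d\ge3$ in $N=2k\ge4$ variables, where $(d,N)\ne(3,4)$, and let $G=\mbZ_d$ consist of scalars. The genus~$0$ potential depends on a broad vector $\alpha$ only through $\eta(\alpha,\alpha)$. There is a broad vector $\phi$ with $\eta(\phi,\phi)=(1-d)^k$ such that the theory on the span of $\phi$ and the narrow sectors is given by Theorem~\ref{theorem:I-function} with
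$$
\mcI=z\sum_{n_0,\ldots,n_{d-2},l\ge0}\frac{s^l}{l!\,z^l}\prod_{a=0}^{d-2}\frac{s_a^{n_a}}{n_a!\,z^{n_a}}\,\Gamma_\nu(z)\,\phi_{\onu},\qquad
\nu=(\underbrace{b,\ldots,b}_k,\underbrace{b+l,\ldots,b+l}_k).
$$
Here $b=\frac1d(1-l+\sum an_a)$ and $\phi_{(0,\ldots,0,1,\ldots,1)}=\phi$. Thus this series determines all genus~$0$ correlators, with any number of broad insertions.
\end{corollary}
\begin{proof}
The monodromy group of the family of all smooth hypersurfaces is Zariski dense in the orthogonal group of the broad sector~\cite{Bea86}. This gives the first claim. Deform $W$ to the polynomial $\sum_{j=1}^k(x_j^{d-1}x_{k+j}+x_{k+j}^d)$. Its only balanced twist in the broad sector is $\nu=(0,\ldots,0,1,\ldots,1)$. The proof of Proposition~\ref{proposition:pairing} gives $\eta(\phi_\nu,\phi_\nu)=\Gamma_{2\nu-q}=(1-d)^k$, which is not zero. It remains to apply Theorem~\ref{theorem:I-function} to $g=sy^{\nu-q}+\sum_as_ay^{aq}$.
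\end{proof}


\end{document}
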